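\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}

\newcounter{prop}[section]
\renewcommand{\theprop}{\thesection.\arabic{prop}}
\newcommand{\npar}{\medskip\par\noindent\refstepcounter{prop}{\bf \theprop.}\ \ }
\newenvironment{mth}[1]{\medskip\par\noindent\refstepcounter{prop}{\bf \theprop.\ \ #1:}\ \itshape}{\medskip\par}
\newenvironment{rem}{\medskip\par\noindent\refstepcounter{prop}{\bf \theprop.\ \ Remark:}\ }{\medskip\par}
\newenvironment{eq}{\refstepcounter{prop}$$}{\leqno{\bf (\theprop)}$$\ignorespacesafterend}
\newcommand{\pf}{\noindent{\bf Proof:}\ }
\newcommand{\findemo}{\hfill$\square$\medskip\par}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\hK}{\widehat{K}}
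\newcommand{\Zi}{\Z[\tfrac1p]}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TR}{\mathrm{TR}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Def}{\mathrm{Def}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{\Large\bf The $K$-theory of integral group rings}\vspace{1ex}
\centerline{\Large\bf in large degrees}\vspace{4ex}
\begin{center}
\begin{minipage}{11cm}
\footnotesize
{\bf Abstract:} Let $G$ be a finite group and $p$ a prime divisor of its order. We show that the number of generators of $K_n(\Z G)\otimes\Z_p$ has polynomial growth in $n$, of degree exactly the $p$-rank of $G$. This is a counterpart in $K$-theory of Quillen's dimension theorem for group cohomology. We also show that for large $n$ all the $p$-torsion of $K_n(\Zi G)$ comes from $K_n(\Z G)$, contrary to what happens in degree~1. Finally, the map $K_n(\Z G)\to K_n(\Zi G)$ is surjective at $p$ for all large $n$ if and only if $G$ has no element of order $p^2$, and in that case it splits.
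\end{minipage}
\end{center}

\section{Introduction}
Fix a prime $p$. For odd $p$, S.~Bouc identifies in \cite{bouc} the {\em genome} of a finite $p$-group $P$, that is, the product of the genotypes of the simple $\Q P$-modules, with the $p$-torsion subgroup of $K_1(\Q P)$. The genome is a tool for a harder problem, which is to pass from the $K$-theory of $\Q G$ to that of $\Z G$, for a finite group~$G$. In degree 1 this is the computation of Whitehead groups (\cite{oliver}, \cite{bouc-romero}).

In higher degrees, it is known that $K_n(\Z G)$ is finitely generated, of known rank, and that its map to $K_n(\Q G)$ has finite kernel (\cite{kuku}, Chapter~7). To our knowledge, the results on the size of the torsion in all degrees concern particular groups. The $K$-theory of $\Z C_p$ is related to big Witt vectors by work of Land and Tamme, of Krause and Nikolaus (see \cite{land-tamme}), and of Bay\i nd\i r and Moulinos (\cite{bm}). Relative groups for $\Z C_{p^k}$ are computed in \cite{bl}. Over a finite field of characteristic $p$, Moselle (\cite{moselle}) treats elementary abelian groups and groups related to $SL_2(\F_q)$.

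Here we consider all finite groups, in large degrees. Write $\hK_n$ for $p$-completed $K$-theory, so that $\hK_n(\Z G)=K_n(\Z G)\otimes\Z_p$, and let
$$\iota_n:\hK_n(\Z G)\longrightarrow \hK_n(\Zi G)$$
be the natural map. Its target is of arithmetic nature, and has a bounded number of generators. We show that its kernel is governed by the elementary abelian $p$-subgroups of $G$, and its cokernel by the cyclic ones.

The main result is Theorem~\ref{growth}. Let $d\geq 1$ be the {\em $p$-rank} of $G$, the largest rank of an elementary abelian $p$-subgroup, and set $a_n=\dim_{\F_p}K_n(\Z G)/p$. There are positive constants $c$ and $C$ such that, for large $n$,
$$a_n\leq Cn^d\qquad\hbox{and}\qquad a_n+a_{n+1}+\cdots+a_{n+8p-1}\geq cn^d\,.$$
The analogous statement for the cohomology of $G$, with exponent $d-1$, is Quillen's dimension theorem (\cite{quillen-spectrum}). In particular the abstract groups $K_n(\Z G)$ determine the $p$-rank of $G$.

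The two other results describe the image of $\iota_n$. For large $n$ it contains the whole torsion subgroup (Theorem~\ref{torsion}). Hence the higher genomes of a $p$-group $P$ eventually come from $\Z P$, whereas in degree 1 only $P/[P,P]$ does. Finally, $\iota_n$ is surjective for all large $n$ if and only if $G$ has no element of order $p^2$, and it is then split (Theorem~\ref{dichotomy}). We do not make the constants, or the meaning of ``large'', explicit.

Sections~\ref{reviewK} and~\ref{reviewTC} collect known results. Section~\ref{rank} uses the filtration of topological cyclic homology by the orders of group elements, which appears in \cite{hn} and \cite{moselle}. The use of a bounded $\TR$ to control circle actions comes from \cite{hw} and \cite{bhls}. Section~\ref{genomes} rests on the vanishing theorem of \cite{bcm}; a comparable phenomenon in large degrees is the even vanishing theorem for $\Z/p^k$ of \cite{akn}. Section~\ref{explicit} adapts to group rings a construction of Soul\'e (\cite{soule}), whose trace was first studied in \cite{bhm}. Examples are given in Section~\ref{examples}.

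\section{Review of higher $K$-groups}\label{reviewK}
\npar We write $\otimes$ for the smash product of spectra, $\Sph$ for the sphere spectrum, and $X/p^s$ for the cofibre of $p^s$ on $X$. Abelian groups are identified with their Eilenberg--Mac\,Lane spectra. For a ring $R$, let $\hK(R)$ be the $p$-completion of the nonconnective $K$-theory spectrum, and $\hK_n(R)=\pi_n\hK(R)$. The $p$-adic valuation is $v_p$. Estimates $O(\cdot)$ refer to large degrees, with constants depending on all the other data.

For a $\Z_p$-module $A$, let $\gen(A)$ be its minimal number of generators. This number does not increase on subquotients, and it is subadditive in exact sequences. Let $\ell_n(X)$ be the length of $\pi_nX$. If $X$ is $p$-complete, then
\begin{eq}\label{uct}
\gen(\pi_nX)\leq \ell_n(X/p)\leq \gen(\pi_nX)+\gen(\pi_{n-1}X)\,.
\end{eq}

\npar\label{K1} Let $K(1)$ be the first Morava $K$-theory at $p$, and let $\theta:\Sigma^q\Sph/p\to\Sph/p$ be the Adams map, where $q=2p-2$ for odd $p$, and $q=8$ for $p=2$. It is a $K(1)$-equivalence. We use the following facts (\cite{bousfield}). A spectrum $X$ is $K(1)$-acyclic if and only if $X\otimes KU/p=0$, and also if and only if $\theta^{-1}X/p=0$. Every $K(1)$-local spectrum $L$ is the fibre of a self map of the $KO$-module $L_{K(1)}(KO\otimes L)$.

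\begin{mth}{Proposition}\label{arith} Let $G$ be a finite group. For large $n$:
\begin{enumerate}
\item The map $\hK_n(\Q_pG)\to\pi_nL_{K(1)}K(\Q_pG)$ is bijective.
\item The numbers $\gen\,\hK_n(\Q_pG)$ and $\gen\,\hK_n(\Zi G)$ are bounded.
\item The torsion subgroup of $\hK_n(\Q_pG)$ has exponent $O(n)$. It is the whole group if $n$ is even.
\end{enumerate}
\end{mth}
\pf Set $m=p|G|$, and let $R$ be $\Q_pG$ or $\Z[\frac1m]G$. Then $R$ is an Azumaya algebra over its centre, so $K(R)$ is a summand of the $K$-theory of a Severi--Brauer scheme (\cite{quillen-K}, \S8). By the Lichtenbaum--Quillen theorem for this scheme (see \cite{cm}, Theorem~1.2), the map $\hK(R)\to L_{K(1)}K(R)$ is bijective on homotopy groups of large degree. This gives Assertion~1, and shows that $\pi_n(K(R)/p)$ is eventually periodic. It is also finite for large $n$. For $\Q_pG$ this follows from Thomason's descent spectral sequence and the finiteness of \'etale cohomology over $p$-adic fields. For $\Z[\frac1m]G$ it follows from the finite generation of the $K$-groups of maximal orders (\cite{kuku}).

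On $\Zi$-algebras, $K$-theory mod $p$ satisfies excision and is insensitive to nilpotent ideals (\cite{weibel}, IV.12). Comparing $\Zi G$ with a maximal order, and localizing the latter, we see that the fibre of $K(\Zi G)/p\to K(\Z[\frac1m]G)/p$ is built from the mod $p$ $K$-theory of finitely many finite fields. Assertion~2 follows, by~(\ref{uct}).

For a $p$-adic field $F$ and $i\geq2$, the group $\hK_{2i}(F)$ and the torsion subgroup of $\hK_{2i-1}(F)$ both have the order of $H^0(F,\Q_p/\Z_p(i))$, which is $O(i)$ (\cite{weibel}, VI.7). If $F$ splits $G$, then multiplication by $[F:\Q_p]$ on $\hK_n(\Q_pG)$ factors through $\hK_n(FG)$, a sum of copies of $\hK_n(F)$. This gives Assertion~3.\findemo

\npar Let $K'(\Z_pG)$ be the $K$-theory of the bounded derived category of finitely generated $\Z_pG$-modules. This category is symmetric monoidal for the derived tensor product over $\Z_p$, and the perfect complexes form a tensor ideal. Let $E(G)$ be the $p$-completed $K$-theory of the quotient, and set $E_n(G)=\pi_nE(G)$. Thus $E(G)$ is a ring spectrum, which is zero if $p\nmid|G|$. There is a cofibre sequence
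\begin{eq}\label{cofibre}
\hK(\Z_pG)\longrightarrow\hK'(\Z_pG)\stackrel{\partial}{\longrightarrow}E(G)
\end{eq}
in which $\partial$ is a ring map.

By localization and d\'evissage, the fibre of $\hK'(\Z_pG)\to\hK(\Q_pG)$ has no homotopy in positive degrees. So for $n\geq2$ we have $\hK'_n(\Z_pG)=\hK_n(\Q_pG)$, and $E_n(G)$ is the $n$-th homotopy group of the cofibre of $\hK(\Z_pG)\to\hK(\Q_pG)$. This is also the cofibre of $\hK(\Z G)\to\hK(\Zi G)$, since $\Z G$ and $\Z_pG$ have the same perfect complexes with $p$-power torsion homology. For $n\geq 2$ we get a map of long exact sequences
\begin{eq}\label{ladder}
\vcenter{\xymatrix@C=4ex{
E_{n+1}(G)\ar[r]\ar@{=}[d]&\hK_n(\Z G)\ar[r]^-{\iota_n}\ar[d]&\hK_n(\Zi G)\ar[r]\ar[d]&E_n(G)\ar@{=}[d]\\
E_{n+1}(G)\ar[r]&\hK_n(\Z_pG)\ar[r]&\hK_n(\Q_pG)\ar[r]^-{\partial}&E_n(G)
}}
\end{eq}

\begin{mth}{Proposition}\label{E} Let $G$ be a finite group.
\begin{enumerate}
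\item The ring spectrum $E(G)$ is $K(1)$-acyclic.
\item The group $|G|\,E_n(G)$ is contained in the sum of the images of the induction maps $E_n(H)\to E_n(G)$, for the cyclic subgroups $H$ of $G$.
\end{enumerate}
\end{mth}
\pf For any ring $R$, the map $K(R)\to K(R[\frac1p])$ is a $K(1)$-equivalence (\cite{bcm}, Theorem~1.1). This gives Assertion~1.

The map $K'_0(\Z_pG)\to K_0(\Q_pG)$ is bijective, because the decomposition map is surjective (\cite{serre}, Theorem~33). By Artin's induction theorem, $|G|$ is therefore an integral combination in $K_0'(\Z_pG)$ of classes $[\Z_p[G/H]]$, with $H$ cyclic. Such a class acts on $E_n(G)$ as $\Ind_H^G\Res_H^G$.\findemo

For a finite field $k$ of characteristic $p$, let $\W_r(k)$ be the group of big Witt vectors of length $r$, that is, the group of units with constant term 1 in $k[t]/(t^{r+1})$. It has order $|k|^r$ and exponent at most $pr$.

\begin{mth}{Theorem}\label{rim} {\rm(\cite{land-tamme}, \cite{bm})} Let $H$ be a cyclic group of order not divisible by $p^2$. There is a finite family of finite fields $k_i$ such that $E_{2r}(H)=0$ and $E_{2r+1}(H)\cong\bigoplus_i\W_r(k_i)$ for all $r\geq1$.
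\end{mth}
\pf We may assume that $p$ divides $|H|$. Then $\Z_pH$ is a product of rings $WC_p$, where $W$ is unramified over $\Z_p$, with residue field $k$ say. By \cite{land-tamme}, every localizing invariant of $\Z$-algebras sends the square with corners $\Z C_p$, $\Z$, $\Z[\zeta_p]$ and $\tau_{\geq0}\Z^{tC_p}$ to a pullback. Apply this to $K(W\otimes_\Z-)$. We have $\tau_{\geq0}\Z^{tC_p}\simeq\THH(\F_p)$ as commutative ring spectra (\cite{ns}, IV.4), so $W\otimes_\Z\tau_{\geq0}\Z^{tC_p}\simeq\THH(k)$ by the uniqueness of \'etale extensions. Hence the factor $WC_p$ contributes $\hK_n(\THH(k))$ to $E_n(H)$, for $n\geq2$. By \cite{bm}, Theorem~1.2, this group is zero for even $n$, and is $\W_r(k)$ for $n=2r+1$.\findemo

\section{Review of topological cyclic homology}\label{reviewTC}
\npar\label{TC} Our reference is \cite{ns}. Let $\T$ be the circle group. A {\em $\T$-spectrum} is a spectrum $X$ with an action of $\T$. It has an operator $\sigma:\pi_nX\to\pi_{n+1}X$ given by the action, and a cofibre sequence $\Sigma X_{h\T}\to X^{h\T}\to X^{t\T}$. The composite $\Sigma X_{h\T}\to X^{h\T}\to X$ is the {\em transfer}. We say that $X$ is {\em induced} if it is of the form $\T_+\otimes X_0$. In this case $X^{t\T}=0$, and the transfer $\Sigma X_0\to X$ is split injective. Moreover, for any $\T$-spectrum $X'$, the product $X\otimes X'$ is then induced from $X_0\otimes X'$.

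For a bounded below cyclotomic spectrum $X$, we write $\TC(X)$ for its $p$-completed topological cyclic homology. If the Frobenius of $X$ is null, then $\TC(X)$ is the $p$-completion of $\Sigma X_{h\T}$, and its natural map to the completion of $X$ is the transfer. The functor $\TC/p$ commutes with colimits of connective cyclotomic spectra (\cite{cmm}, \S2). For a finite group $G$, the cyclotomic trace identifies $\hK_n(\Z_pG)$ with $\pi_n\TC(\THH(\Z G))$, for $n\geq1$ (\cite{hm}).

\npar\label{loops} Let $V$ be a finite $p$-local spectrum of type 2, for instance the cofibre of a power of $\theta$, and set
$$M=\THH(\Z)\otimes V\,.$$
There is an equivalence of cyclotomic spectra $\THH(\Z G)\simeq\THH(\Z)\otimes LBG_+$, where $LBG$ is the free loop space of $BG$, with the Frobenius given by the $p$-th power of loops (\cite{ns}, IV.3). The components of $LBG$ correspond to the conjugacy classes of $G$, and the component $L_g$ of $g$ is a model of $BC_G(g)$.

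For a union $S$ of conjugacy classes, let $L_S$ be the corresponding union of components. If $S$ is stable under $p$-th powers, then $M\otimes L_{S+}$ is cyclotomic, and we set $\Theta(S)=\TC(M\otimes L_{S+})$. In large degrees, $\Theta(G)$ has the same homotopy groups as $K(\Z_pG)\otimes V$. Let $S\subseteq S'$ be two such sets, with $g^p\in S$ for all $g\in S'$. Then the Frobenius of $L_{S'}/L_S$ is the constant map, so there is a cofibre sequence
\begin{eq}\label{strata}
\Theta(S)\longrightarrow\Theta(S')\longrightarrow\Sigma\big(M\otimes (L_{S'-S})_+\big)_{h\T}\,.
\end{eq}

\begin{mth}{Theorem}\label{THHZ} With this notation:
\begin{enumerate}
\item The ring $\pi_*(\THH(\Z)\otimes_\Z\F_p)$ is $\Lambda(\lambda)\otimes\F_p[\mu]$, with $\lambda$ of degree $2p-1$ and $\mu$ of degree $2p$. The operator $\sigma$ is a derivation of $H_*(\THH(\Z);\F_p)$. If $\xi$ is a generator of $H_{2p-2}(\Z;\F_p)\cong\F_p$, then $\sigma\xi$ maps to a nonzero multiple of $\lambda$.
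\item There is a cofibre sequence of $\T$-spectra $B_{hC_p}\to B\to M$, in which $B$ has only finitely many nonzero homotopy groups, all killed by a power of $p$. Here $\T$ acts on $B_{hC_p}$ through $\T\cong\T/C_p$.
\end{enumerate}
\end{mth}
\pf In Assertion~1, $H_*(\Z;\F_p)$ is the homology of the Eilenberg--Mac\,Lane spectrum. The result is due to B\"okstedt; see \cite{ar}, \S5. In Assertion~2, take $B=\TR(\Z)\otimes V$. The cofibre sequence is in \cite{an}, \S3. The boundedness of $B$ is the case $BP\langle0\rangle=\Z_{(p)}$ of \cite{hw}, Theorem~G.\findemo

\begin{mth}{Theorem}\label{quillen} {\rm(\cite{quillen-spectrum}, \cite{evens})} Let $H$ be a finite group of $p$-rank at most $d$, where $d\geq1$. For any finite $\Z_pH$-module $A$, the length of $H_n(H;A)$ is $O(n^{d-1})$. If the $p$-rank is equal to $d$, there is $c>0$ such that $\sum_{i\leq n}\dim H_i(H;\F_p)\geq cn^d$ for all $n\geq 0$.
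\end{mth}

\section{$K$-theory and $p$-rank}\label{rank}
In this section $G$ has $p$-rank $d\geq1$, and we keep the notation of Paragraph~\ref{loops}. The homotopy orbit spectral sequence only bounds the last term of (\ref{strata}) by $O(n^{d+1})$. We first gain one power of $n$, and then show that no more can be gained.

\begin{mth}{Lemma}\label{bundle} Let $Y\to\C P^\infty$ be a principal $\T$-bundle whose Euler class is divisible by $p$. Then $\F_p\otimes Y_+$ is induced.
\end{mth}
\pf By the Gysin sequence, each $H_i(Y;\F_p)$ has dimension 1, and $\sigma:H_{2i}\to H_{2i+1}$ is bijective. So the generators of even degree define an equivalence $\T_+\otimes\bigoplus_{i\geq0}\Sigma^{2i}\F_p\to\F_p\otimes Y_+$.\findemo

\begin{mth}{Lemma}\label{upper} Let $Y$ be a $\T$-space with finite mod $p$ homology groups, such that $\dim H_n(Y;\F_p)=O(n^{d-1})$. Then $\ell_n\big((M\otimes Y_+)_{h\T}\big)=O(n^d)$.
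\end{mth}
\pf Let $\T$ act on $\C^k$ by scalars, and consider the cofibre sequence
$$S(\C^k)_+\longrightarrow S^0\stackrel{a^k}{\longrightarrow}S^{\C^k}\,.$$
Call a $\T$-spectrum $N$ {\em nilpotent} if $a^k\otimes N$ is equivariantly null for some $k$. Induced spectra are nilpotent, since $a$ is null after forgetting the action. Shifts and extensions of nilpotent spectra are nilpotent.

The $\T$-spectrum $B$ of Theorem~\ref{THHZ} is a finite extension of shifts of $\F_p$-vector spaces $A$, with trivial action. Each $A_{hC_p}=A\otimes(S^\infty/C_p)_+$ is induced, by Lemma~\ref{bundle}. So $a^k\otimes B_{hC_p}$ is null for some $k$. By naturality, the composite
$$M\stackrel{a^k}{\longrightarrow}S^{\C^k}\otimes M\longrightarrow S^{\C^k}\otimes\Sigma B_{hC_p}$$
is null, and $a^k\otimes M$ factors through $S^{\C^k}\otimes B$. This spectrum is bounded above. Hence $a^k\otimes M$ factors equivariantly through a truncation $\tau_{\leq b}M$.

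Now consider the map induced by $a^k$ on $\pi_n(M\otimes Y_+)_{h\T}$. Bounding its kernel and its image, we get
$$\ell_n\big((M\otimes Y_+)_{h\T}\big)\leq\ell_n\big((S(\C^k)_+\otimes M\otimes Y_+)_{h\T}\big)+\ell_n\big((\tau_{\leq b}M\otimes Y_+)_{h\T}\big)\,.$$
As $S(\C^k)$ consists of $k$ free $\T$-cells, the first term is at most $\sum_{j<k}\ell_{n-2j}(M\otimes Y_+)$. The spectrum $M$ is bounded below, and the lengths $\ell_i(M)$ are bounded, by Theorem~\ref{THHZ}. So this term is $O(n^d)$, by the Atiyah--Hirzebruch spectral sequence. The spectrum in the second term is a finite extension of shifts of $\F_p\otimes (Y_{h\T})_+$, and $\dim H_n(Y_{h\T};\F_p)\leq\sum_{i\leq n}\dim H_i(Y;\F_p)=O(n^d)$.\findemo

\begin{mth}{Lemma}\label{regular} Let $S_0$ be the set of elements of $G$ of order prime to $p$. Then $\ell_n\Theta(S_0)$ and $\ell_n\Theta(\{1\})$ are $O(n^{d-1})$.
\end{mth}
\pf The spectrum $\Theta(S_0)$ is the sum of the $\Theta(S_H)$, where $H$ runs over the cyclic $p'$-subgroups of $G$ up to conjugacy, and $S_H$ is the set of generators of conjugates of $H$. The summand for $H=1$ is $\Theta(\{1\})$.

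Fix $H$, and let $L'\subseteq LBH$ be the union of the components of the generators of $H$. The group $\overline{N}=N_G(H)/H$ acts on $BH$, hence on $L'$, compatibly with the circle action and the Frobenius. The space $L'_{h\overline{N}}$ classifies the groupoid of generators of $H$ under conjugation by $N_G(H)$, so it is equivalent to $L_{S_H}$. By Paragraph~\ref{TC},
$$\Theta(S_H)\simeq\TC(M\otimes L'_+)_{h\overline{N}}\,.$$
The spectrum $\TC(M\otimes L'_+)$ is a summand of $\TC(\THH(\Z H))\otimes V$. The latter is bounded below and has finite homotopy groups, since $\Z_pH$ is a product of rings of integers of $p$-adic fields. These groups vanish in large degrees, by Assertion~1 of Proposition~\ref{arith}, since $E(H)=0$ and $V$ is $K(1)$-acyclic. As $\overline{N}$ has $p$-rank at most $d$, the homotopy orbit spectral sequence and Theorem~\ref{quillen} give the result.\findemo

\begin{mth}{Proposition}\label{upperV} For any finite $p$-local spectrum $V$ of type 2, we have $\ell_n\big(K(\Z_pG)\otimes V\big)=O(n^d)$.
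\end{mth}
\pf Let $S_k$ be the set of $g\in G$ such that $g^{p^k}\in S_0$. Then $S_k=G$ for large $k$. Apply (\ref{strata}) to the pairs $S_{k-1}\subseteq S_k$. The spaces $L_{S_k-S_{k-1}}$ are finite unions of classifying spaces of subgroups of $G$, so Lemma~\ref{upper} applies to them, by Theorem~\ref{quillen}. The remaining term $\Theta(S_0)$ is bounded by Lemma~\ref{regular}.\findemo

\npar\label{choice} For the lower bound we choose $V$ more carefully. Let $V_1=\Sph\cup e^{2p-2}$ be the cofibre of the first $p$-torsion element in the stable stems, which is $\alpha_1$ for odd $p$ and $\eta$ for $p=2$. Let $V_2$ be the cofibre of $\theta$. Take $V=V_1\otimes V_2$.

\begin{mth}{Lemma}\label{summand} For this choice of $V$, set $N=\bigoplus_{k\geq1}\Sigma^{2pk-2}\F_p$. There is a map of $\T$-spectra $\T_+\otimes N\to M$ which is split injective after forgetting the action.
\end{mth}
\pf For degree reasons $\Z\otimes\theta$ is null, so $\Z\otimes V$ is a sum of shifts of $\F_p$, as a $\Z$-module. Hence the underlying spectrum of $M$ is an $\F_p$-module. We claim that $\sigma$ is nonzero on $\pi_{2pk-2}M$, for all $k\geq1$.

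The unit $\Sph\to\F_p$ extends over $V_1$ and $V_2$, and then over $V$ by multiplication. This maps the homotopy groups of $\THH(\Z)\otimes V_1$, of $\THH(\Z)/p$ and of $M$ to $H_*=H_*(\THH(\Z);\F_p)$, compatibly with $\sigma$ and with products. The attaching map of $V_1$ is detected by the Steenrod operation $P^1$, or $Sq^2$ if $p=2$. So the top class $e\in\pi_{2p-2}(\Z\otimes V_1)$ maps to a generator $\xi$ as in Theorem~\ref{THHZ}. Let $m\in H_*$ be the image of $\mu^{k-1}\in\pi_{2p(k-1)}(\THH(\Z)/p)$. Then $\sigma m=0$, since $\pi_{2p(k-1)+1}(\THH(\Z)/p)=0$. The product of $e$ and $\mu^{k-1}$ gives a class $y_k\in\pi_{2pk-2}M$ with image $\xi m$. Now $\sigma(\xi m)=\sigma\xi\cdot m$ maps to a nonzero multiple of $\lambda\mu^{k-1}$ in $\pi_*(\THH(\Z)\otimes_\Z\F_p)$. Thus $\sigma y_k\neq0$, as claimed.

The classes $y_k$ define a map of spectra $N\to M$, hence a map of $\T$-spectra $\T_+\otimes N\to M$. It sends a basis of $\pi_*(\T_+\otimes N)$ to the nonzero classes $y_k$ and $\sigma y_k$, whose degrees are all distinct. So it is injective on homotopy. Both spectra are sums of shifts of $\F_p$, so a retraction on homotopy groups is induced by a map of spectra. The composite is a self equivalence of $\T_+\otimes N$.\findemo

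\begin{mth}{Proposition}\label{lowerV} For $V$ as in Paragraph~\ref{choice}, there is $c>0$ such that $\sum_{n=m}^{m+2p-1}\ell_n\big(K(\Z_pG)\otimes V\big)\geq cm^d$ for large $m$.
\end{mth}
\pf Choose $h\neq1$ in an elementary abelian $p$-subgroup of rank $d$. Then $C_G(h)$ has $p$-rank $d$. Set $Y=L_h$, and let $S$ consist of 1 and the conjugates of $h$. By naturality of the map $\TC(X)\to X$, the square
$$\xymatrix{
\Theta(S)\ar[r]\ar[d]&\Sigma(M\otimes Y_+)_{h\T}\ar[d]^-{\rm transfer}\\
\Theta(G)\ar[r]&M\otimes Y_+
}$$
commutes, where the bottom map is $\Theta(G)\to M\otimes LBG_+$ followed by the projection. On $\pi_n$, the cokernel of the top map embeds in $\pi_{n-1}\Theta(\{1\})$, by (\ref{strata}). So it has length $O(n^{d-1})$, by Lemma~\ref{regular}.

By Lemma~\ref{summand}, the induced $\T$-spectrum $\T_+\otimes N\otimes Y_+$ maps to $M\otimes Y_+$, injectively on homotopy. Hence the image of the transfer in $\pi_n(M\otimes Y_+)$ has length at least $\ell_{n-1}(N\otimes Y_+)$. It follows that
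$$\ell_n\Theta(G)\geq\sum_{k\geq1}\dim H_{n+1-2pk}\big(C_G(h);\F_p\big)-O(n^{d-1})\,.$$
When $n$ runs from $m$ to $m+2p-1$, each homological degree $i\leq m$ occurs exactly once on the right. We conclude by Theorem~\ref{quillen}.\findemo

\begin{mth}{Theorem}\label{growth} Let $G$ be a finite group of $p$-rank $d\geq1$, and set $a_n=\dim_{\F_p}K_n(\Z G)/p$.
\begin{enumerate}
\item There are positive constants $c$ and $C$ such that, for large $n$,
$$a_n\leq Cn^d\qquad\hbox{and}\qquad a_n+a_{n+1}+\cdots+a_{n+8p-1}\geq cn^d\,.$$
\item The numbers of generators of $\ker\iota_n$, of $\hK_n(\Z_pG)$ and of $E_{n+1}(G)$ are all equal to $a_n+O(1)$.
\item In a decomposition of $\hK_n(\Z G)$ into cyclic $\Z_p$-modules, all but $O(n)$ of the factors have order dividing $|G|$.
\end{enumerate}
\end{mth}
\pf We have $a_n=\gen\,\hK_n(\Z G)$. So Assertion~2 follows from (\ref{ladder}) and Proposition~\ref{arith}.

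Write $E=E(G)$. By Proposition~\ref{E} and Paragraph~\ref{K1}, the telescope of $\theta$ on the ring spectrum $E\otimes\mathrm{End}(\Sph/p)$ is zero. So some power $\theta^k$ kills the unit of this ring, and therefore acts as zero on $\pi_*(E/p)$. Let $V$ be the cofibre of $\theta^k$. Then $\pi_n(E/p)$ embeds in $\pi_n(E\otimes V)$. By (\ref{uct}), (\ref{cofibre}) and Propositions~\ref{arith} and~\ref{upperV},
$$\gen\,E_n(G)\leq\ell_n(E\otimes V)\leq\ell_{n-1}\big(K(\Z_pG)\otimes V\big)+O(1)=O(n^d)\,.$$
This is the upper bound.

The spectrum $V$ of Paragraph~\ref{choice} is built from four spectra $\Sigma^j\Sph/p$, with $0\leq j\leq q+2p-1$. By (\ref{uct}), the sum in Proposition~\ref{lowerV} is at most $8\sum_i\gen\,\hK_i(\Z_pG)$, where $m-q-2p\leq i\leq m+2p-1$. There are $q+4p\leq8p$ such degrees $i$. With Assertion~2, this is the lower bound.

Finally, the upper bound for cyclic groups and Proposition~\ref{E} show that $|G|\,E_{n+1}(G)$ has $O(n)$ generators. By (\ref{ladder}) and Proposition~\ref{arith}, so does $|G|\,\hK_n(\Z G)$. This is Assertion~3.\findemo

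A sum over several degrees is needed in Assertion~1: for $G=C_p$, the numbers $a_{2r+1}$ are bounded, by Theorem~\ref{rim}.

\begin{mth}{Corollary} Let $G$ and $G'$ be finite groups such that $K_n(\Z G)\cong K_n(\Z G')$ for all large $n$. Then $G$ and $G'$ have the same $p$-rank, for every prime $p$. In particular their orders have the same prime divisors, and if one of them has periodic cohomology, so does the other.
\end{mth}
\pf If $p\nmid|G|$, then $E(G)=0$, and $a_n$ is bounded. So in all cases the $p$-rank is the least integer $d\geq 0$ such that $a_n=O(n^d)$. A finite group has periodic cohomology if and only if all its $p$-ranks are at most 1.\findemo

\section{$K$-theory and higher genomes}\label{genomes}
We turn to the image of $\iota_n$. The point is that $\partial$ is divisible, in degree $n$, by a power of $p$ whose exponent grows linearly with $n$.

\begin{mth}{Lemma}\label{divisible} Let $E$ be a $K(1)$-acyclic ring spectrum, let $L$ be a $K(1)$-local spectrum, and let $f:\tau_{\geq n_0}L\to E$ be a map of spectra. There is an integer $c$ such that $f/p^s$ is zero on $\pi_n$, whenever $s\geq1$ and $n>n_0+cs$.
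\end{mth}
\pf Set $h^s_*(X)=\pi_*(E\otimes X/p^s)$. Call a spectrum $X$ {\em good} if there is an integer $c\geq0$ such that $\tau_{\geq n+cs}X\to\tau_{\geq n}X$ is zero on $h_*^s$, for all $n\in\Z$ and $s\geq1$.

Any $KU$-module $X$ is good. Indeed, let $\beta\in\pi_2ku$ be the Bott class. Since $E\otimes KU/p=0$, some power $\beta^e$ is divisible by $p$ in the ring $\pi_*(E\otimes ku)$. The group $h^s_*(\tau_{\geq n}X)$ is a module over this ring, and it is killed by $p^{2s}$, hence by $\beta^{2es}$. But the map $\tau_{\geq n+4es}X\to\tau_{\geq n}X$ identifies with multiplication by $\beta^{2es}$.

Shifts and retracts of good spectra are good. Let $X'\to X\to X''$ be a fibre sequence, where $X$ and $X''$ are good, with constants $c$ and $c''$. Let $Q_n$ be the fibre of $\tau_{\geq n}X\to\tau_{\geq n}X''$. By the long exact sequence, the map $Q_{n+(c+c'')s}\to Q_n$ is zero on $h_*^s$. The spectrum $Q_{n+1}$ is $n$-connective, so for $m>n$ the map $\tau_{\geq m}X'\to\tau_{\geq n}X'$ factors as
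$$\tau_{\geq m}X'\longrightarrow Q_m\longrightarrow Q_{n+1}\longrightarrow\tau_{\geq n}X'\,.$$
Hence $X'$ is good, with constant $c+c''+1$. So the good spectra form a thick subcategory.

If $X$ is a $KO$-module, then $X/\eta\simeq X\otimes_{KO}KU$ is good. So is $X$, which is a retract of $X/\eta^4$. By Paragraph~\ref{K1}, the spectrum $L$ is good, with constant $c$ say.

Every class in $\pi_n(\tau_{\geq n_0}L/p^s)$, for $n>n_0$, comes from $\tau_{\geq n-1}L/p^s$. If $n>n_0+cs$, its image in $h^s_n(\tau_{\geq n_0}L)$ is therefore zero. Since $E$ is a ring, $f$ factors through $E\otimes\tau_{\geq n_0}L$, and the lemma follows.\findemo

\npar\label{apply} By Propositions~\ref{arith} and~\ref{E}, the lemma applies to the restriction of $\partial:\hK'(\Z_pG)\to E(G)$ to a highly connected cover. So if $s(n)=O(\log n)$, then for large $n$ the maps $\partial/p^s$, for $1\leq s\leq s(n)$, vanish on $\pi_n$ and on $\pi_{n+1}$.

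\begin{mth}{Theorem}\label{torsion} Let $G$ be a finite group. For large $n$:
\begin{enumerate}
\item Every torsion element of $\hK_n(\Q_pG)$ is the image of an element of $\hK_n(\Z_pG)$ of the same order.
\item The image of $\iota_n$ contains the torsion subgroup of $\hK_n(\Zi G)$. If $n$ is even, then $\iota_n$ is surjective.
\end{enumerate}
\end{mth}
\pf Let $x\in\hK_n(\Q_pG)=\hK'_n(\Z_pG)$ have order $p^s>1$. Then $s=O(\log n)$, by Proposition~\ref{arith}. The element $x$ is the Bockstein of a class in $\pi_{n+1}(\hK'(\Z_pG)/p^s)$. By Paragraph~\ref{apply} and (\ref{cofibre}), this class lifts to $\pi_{n+1}(\hK(\Z_pG)/p^s)$. The Bockstein of such a lift is killed by $p^s$ and maps to $x$. This proves Assertion~1.

In particular $\partial$ vanishes on the torsion subgroup of $\hK_n(\Q_pG)$, which is the whole group for even $n$. Assertion~2 follows from (\ref{ladder}).\findemo

For odd $p$ and a finite $p$-group $P$, define the {\em $r$-th genome} $\Gamma_r(P)$ as the $p$-torsion subgroup of $K_{2r+1}(\Q P)$. Then $\Gamma_0(P)$ is the genome of \cite{bouc}. By Wall's theorem (\cite{oliver}, Theorem~7.4), the part of $\Gamma_0(P)$ which comes from $K_1(\Z P)$ is isomorphic to $P/[P,P]$.

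\begin{mth}{Corollary} Let $p$ be odd and let $P$ be a finite $p$-group. For large $r$, the $p$-torsion subgroup of $K_{2r+1}(\Z P)$ maps onto $\Gamma_r(P)$.
\end{mth}
\pf The ring $\Zi P$ is Morita equivalent to a product of rings $\Z[\frac1p,\zeta_{p^k}]$. So $K_{2r+1}(\Zi P)=K_{2r+1}(\Q P)$ for $r\geq1$, by Soul\'e's theorem (\cite{weibel}, V.6.8). By Theorem~\ref{torsion}, every element of $\Gamma_r(P)$ lifts to $\hK_{2r+1}(\Z P)$. The lift is a torsion element, since $K_{2r+1}(\Z P)\to K_{2r+1}(\Q P)$ has finite kernel.\findemo

\begin{mth}{Proposition}\label{split} Suppose that $G$ has no element of order $p^2$. Then $E_n(G)$ has exponent $O(n)$, and for large $n$ the sequence
$$0\longrightarrow E_{n+1}(G)\longrightarrow\hK_n(\Z G)\stackrel{\iota_n}{\longrightarrow}\hK_n(\Zi G)\longrightarrow0$$
is exact and split.
\end{mth}
\pf The first assertion follows from Proposition~\ref{E} and Theorem~\ref{rim}. Choose $s=O(\log n)$ such that $p^s$ kills $E_j(G)$ for $j=n$ and $j=n+1$. Then $E_j(G)$ embeds in $\pi_j(E(G)/p^s)$. By Paragraph~\ref{apply}, the map $\partial$ is zero in these two degrees, for large $n$. So both rows of (\ref{ladder}) give short exact sequences, and the top one is the pullback of the bottom one. The bottom one splits: write $\hK_n(\Q_pG)$ as a finite sum of cyclic $\Z_p$-modules, and lift the generators of finite order by Theorem~\ref{torsion}.\findemo

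\section{Explicit classes and deflation}\label{explicit}
We now show that an element of order $p^2$ prevents $\iota_n$ from being surjective. The obstruction comes from cyclic homology, and is a higher analogue of the group logarithm of Oliver and Taylor (see \cite{oliver}).

\npar\label{gamma} Fix $r\geq1$. For $m\geq0$, let $P_m\subset\T$ be the group generated by $x_m=e^{2\pi i/p^m}$. Let $\Res$ and $\Def$ be the two maps $\hK(\Z_pP_{m+1})\to\hK(\Z_pP_m)$ given by restriction of scalars, and by the ring homomorphism $x_{m+1}\mapsto x_m$.

Let $k\geq1$, and let $g$ be a generator of $P_k$. The homotopy orbit space of $\T$ on the component $L_g$ of $LBP_k$ is $B\Lambda_g$, where
$$\Lambda_g=(P_k\times\R)/\langle(g,-1)\rangle\cong\R/p^k\Z\,.$$
So $L_g$ is a principal $\T$-bundle over $B\Lambda_g\simeq\C P^\infty$, whose Euler class is $p^k$ times a generator. By Lemma~\ref{bundle}, the spectrum $(\Z\otimes L_{g+})^{t\T}$ is $p$-adically zero. Hence the $p$-completion $D_g$ of $(\Z\otimes L_{g+})^{h\T}$ satisfies
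$$\pi_{2r+1}D_g=H_{2r}(B\Lambda_g;\Z_p)=\Z_p\,,$$
the generator being given by the orientation of $\R$. The cyclotomic trace and the map $\THH(\Z)\to\Z$ give a map $\hK(\Z_pP_k)\to D_g$. Summing over the generators $g$ of $P_k$, we get a homomorphism
$$\gamma_k:\hK_{2r+1}(\Z_pP_k)\longrightarrow\Z_p\,.$$

\begin{mth}{Lemma}\label{deflation} The map $\gamma_k$ is invariant under $\mathrm{Aut}(P_k)$, it vanishes on the image of $\hK_{2r+1}(\Z_p)$, and $\gamma_k\circ\Def=p^r\gamma_{k+1}$.
\end{mth}
\pf All three assertions follow from the naturality of the trace for group homomorphisms. For the last one, note that $g$ generates $P_{k+1}$ if and only if $g^p$ generates $P_k$. The map $\Lambda_g\to\Lambda_{g^p}$ is then the covering $\R/p^{k+1}\Z\to\R/p^k\Z$ of degree $p$, which multiplies $H_{2r}$ of the classifying spaces by $p^r$.\findemo

\npar\label{soule} Consider the unit $u_m=1+x_m+\cdots+x_m^p$ of the local ring $\Z_pP_m$. It is the value at $x_m$ of the polynomial $(1-X^{p+1})/(1-X)$, whose norm from $\Z[X]$ to $\Z[X^p]$ is $(1-X^{p(p+1)})/(1-X^p)$. So in $K_1$ we have
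$$\Res\,u_{m+1}=u_m=\Def\,u_{m+1}\,.$$
For $m\geq k\geq0$, let $s_{k,m}:\Sigma\Sigma^\infty BP_m\to\hK(\Z_pP_k)$ be the product of $u_m$ with the assembly map $\Sigma^\infty BP_m\to K(\Z_pP_m)$, followed by restriction to $P_k$. By the projection formula, $s_{k,m+1}$ extends $s_{k,m}$. The modules $\hK_n(\Z_pP_k)$ are finitely generated for $n\geq2$, by (\ref{ladder}), hence compact, so no $\lim^1$ term occurs. The maps $s_{k,m}$ thus define a unique homotopy class on the union of the $BP_m$. This union is $p$-adically equivalent to $B\T=\C P^\infty$, and we obtain
$$s_k:\Sigma\Sigma^\infty\C P^\infty\longrightarrow\hK(\Z_pP_k)\,.$$
Let $\beta^r\in\pi_{2r}\Sigma^\infty\C P^\infty$ be the $r$-th Pontryagin power of the bottom cell. Its Hurewicz image is $r!\,b_r$, where $b_r$ generates $H_{2r}(\C P^\infty)$. Set
$$z_k=s_k(\beta^r)\in\hK_{2r+1}(\Z_pP_k)\,.$$
Let $F=\Q_p(\zeta_p)$, so that $\Q_pP_1=\Q_p\times F$. We identify $\hK_{2r+1}(\Z_p)$ with $\hK_{2r+1}(\Q_p)$.

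\begin{mth}{Lemma}\label{classes} With this notation:
\begin{enumerate}
\item We have $\Res\,z_{k+1}=z_k$ and $\Def\,z_{k+1}=p^rz_k$.
\item The class $z_0$ comes from $\hK_{2r+1}(\Z)$.
\item There is $w\in\hK_{2r+1}(\Z_pP_1)$ with image $\big((p^{r+1}-1)z_0,0\big)$ in $\hK_{2r+1}(\Q_p\times F)$, such that $\gamma_1(w)=(p-1)\gamma_1(z_1)$.
\item If $r$ is even and divisible by $p-1$, then $v_p\big(\gamma_1(z_1)\big)\leq v_p(r!)+1$.
\end{enumerate}
\end{mth}
\pf The first formula of Assertion~1 is clear. Deflation by $P_1$ commutes with restriction to subgroups containing $P_1$. So $\Def\circ s_{k+1}=s_k\circ\psi$, where $\psi$ is induced by the $p$-th power map of $\T$. As $\psi(\beta^r)=p^r\beta^r$, the second formula follows.

Thus the image of $z_1$ in $\hK_{2r+1}(\Q_p\times F)$ has the form $(p^rz_0,z_F)$. The equality $\Res\,z_1=z_0$ shows that the transfer of $z_F$ to $\Q_p$ is $(1-p^r)z_0$. Now $\Z_pP_m\otimes_{\Z_pP_1}F=\Q_p(\zeta_{p^m})$, and $u_m$ maps to a unit of $\Z[\zeta_{p^m}]$. The group $K_1$ of this ring is its group of units, by the theorem of Bass, Milnor and Serre. So the construction of Paragraph~\ref{soule} can be carried out with the rings $\Z[\zeta_{p^m}]$. Since transfers commute with base change, it gives a class in $\hK_{2r+1}(\Z[\zeta_p])$ with image $z_F$. Its transfer to $\Z$ maps to $(1-p^r)z_0$, which proves Assertion~2.

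Let $z_0'$ be the image of $z_0$ in $\hK_{2r+1}(\Z_pP_1)$, and set
$$w=\sum_{\alpha\in\mathrm{Aut}(P_1)}\alpha(z_1)-(1-p^r)z_0'\,.$$
The sum of the Galois conjugates of $z_F$ is the extension to $F$ of its transfer. So the component of $w$ at $F$ is zero. Its component at $\Q_p$ is $\big((p-1)p^r-1+p^r\big)z_0$. With Lemma~\ref{deflation}, this gives Assertion~3.

For Assertion~4, let $k\geq1$, write $x=x_k$, and let $g$ generate $P_k$. Since $D_g$ is a $\Z$-module, the composite of $s_k$ with the map to $D_g$ extends to a $\Z$-linear map $\Sigma\,\Z\otimes\C P^\infty\to D_g$. Let $c_g\in\pi_{2r+1}D_g=\Z_p$ be the image of $b_r$. Then
$$\gamma_k(z_k)=r!\,\sum_gc_g\,.$$

We compute $c_g$ modulo $p^k$ in Hochschild homology, which is the algebra $\Z P_k\otimes H_*(P_k;\Z/p^k)$. By the Gysin sequence, the forgetful map from $\pi_{2r+1}D_x$ to $H_{2r+1}(L_x)=H_{2r+1}(P_k)\cong\Z/p^k$ sends 1 to a generator $\omega$. The automorphism $x\mapsto x^j$ multiplies $H_{2r+1}(P_k)$ by $j^{r+1}$. So for $g=x^j$, the element $1\in\pi_{2r+1}D_g$ maps to $x^j\otimes j^{r+1}\omega$.

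On the other hand, the reduction of $b_r$ modulo $p^k$ comes from a generator $b$ of $H_{2r}(P_k;\Z/p^k)$, and on $BP_k$ the map $s_k$ is the product of $u_k$ with the assembly map. The trace to Hochschild homology is multiplicative. It takes the assembly map to the inclusion of the constant loops, and $u_k$ to
$$u_k^{-1}du_k=\sum_j\nu_j\,x^j\otimes[x]\,,\qquad\hbox{where}\quad u_k\sum_j\nu_jx^j=\sum_{j=1}^pjx^j\ \hbox{ in }(\Z/p^k)P_k\,.$$
Here $[x]\in H_1(P_k)$, and the product $[x]\cdot b$ generates $H_{2r+1}(P_k;\Z/p^k)$. So there is a unit $\varepsilon$, independent of $j$, such that
$$c_{x^j}\equiv\varepsilon\,j^{-r-1}\nu_j\pmod{p^k}\,.$$

If $p$ is odd, take $k=1$. Then $u_1=1+\sum_{j<p}x^j$, and $\sum_{j<p}x^j$ kills $\sum_jjx^j$ in $\F_pP_1$. So $\nu_j=j$, and $\sum_gc_g\equiv\varepsilon\sum_{j=1}^{p-1}j^{-r}\equiv-\varepsilon$ is a unit.

If $p=2$, take $k=2$. We have $(1+x+x^2)(1+x-x^3)=x+2x^2$, so $\nu_1=1$ and $\nu_3=-1$. As $r$ is even, $\sum_gc_g\equiv2\pmod4$. Finally $\gamma_1(z_1)=\gamma_2(z_2)$, by Assertion~1 and Lemma~\ref{deflation}.\findemo

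\begin{mth}{Theorem}\label{dichotomy} For a finite group $G$ and a prime $p$, the following conditions are equivalent:
\begin{enumerate}
\item The group $G$ has no element of order $p^2$.
\item The map $\iota_n$ is split surjective for all large $n$.
\item The cokernels of the maps $\iota_n$, for large $n$, have bounded exponent.
\end{enumerate}
If they fail and $p$ is odd, then the cokernel of $\iota_{2r+1}$ has exponent at least $p^{r/2-O(1)}$, for $r$ divisible by $p-1$.
\end{mth}
\pf Condition~1 implies Condition~2 by Proposition~\ref{split}, and Condition~2 implies Condition~3. Suppose now that $G$ contains a copy of $P_2$. Let $r$ be even and divisible by $p-1$.

The table of marks of the cyclic $p$-subgroups $Q$ of $G$ is triangular and invertible over $\Q$. So there is an integral combination $U$ of the $G$-sets $G/Q$ whose character takes a constant value $t>0$ on the $p$-elements of $G$. The modules $\Zi[G/Q]$ are projective over $\Zi G$, so tensoring with $U$ defines a map $\hK(\Z)\to\hK(\Zi G)$. Apply this map to a preimage of $z_0$, which exists by Lemma~\ref{classes}, and call the result $y$. After extension to $\Q_p$ and restriction to $P_2$, the class $y$ becomes $tz_0$ in the factor of $\Q_pP_2$ given by the trivial character, and zero in the other factors.

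Suppose that $p^ey$ is in the image of $\iota_{2r+1}$. Extend a preimage to $\Z_pG$ and restrict it to $P_2$. This gives $y'\in\hK_{2r+1}(\Z_pP_2)$ such that $\Def\,y'$ has image $(p^etz_0,0)$ in $\hK_{2r+1}(\Q_p\times F)$. By Theorem~\ref{rim} we have $E_{2r+2}(P_1)=0$, so $\hK_{2r+1}(\Z_pP_1)$ embeds in this group. Hence
$$(p^{r+1}-1)\,\Def\,y'=p^et\,w\,.$$
Apply $\gamma_1$. The left hand side becomes a multiple of $p^r$, by Lemma~\ref{deflation}. By Lemma~\ref{classes}, it follows that
$$e\geq r-v_p(r!)-v_p(t)-1\,.$$
For odd $p$ we have $r-v_p(r!)\geq r/2$. For $p=2$, the number $r-v_2(r!)$ is the sum of the binary digits of $r$, which is unbounded on even integers. So Condition~3 fails.\findemo

\section{Examples}\label{examples}
\begin{mth}{Proposition}\label{order} Let $G$ have $p$-rank $d\geq1$, and no element of order $p^2$. For large $n$, the module $\hK_n(\Z G)$ is the direct sum of $\hK_n(\Zi G)$ and of a finite $p$-group of exponent $O(n)$ and order $p^{O(n^d)}$. For some $c>0$, this order is at least $p^{cn^d}$ in at least one of any $8p$ consecutive large degrees $n$.
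\end{mth}
\pf By Proposition~\ref{split}, the second summand is $E_{n+1}(G)$. Its subgroup $|G|\,E_{n+1}(G)$ has length $O(n)$, by Proposition~\ref{E} and Theorem~\ref{rim}. The quotient has length at most $v_p(|G|)\,\gen\,E_{n+1}(G)$. Both estimates now follow from Theorem~\ref{growth}.\findemo

\npar Let $p$ be odd, and consider the two extra-special groups of order $p^{2k+1}$, whose Whitehead groups are the subject of \cite{bouc-romero}. They have isomorphic rational group algebras, hence the same genomes $\Gamma_r$. Both have $p$-rank $k+1$, so for both the number of generators of $\hK_n(\Z G)$ has growth $n^{k+1}$. For the group of exponent $p$, the map $\iota_n$ is split surjective for large $n$. For the group of exponent $p^2$, its cokernel grows exponentially along an arithmetic progression.

\npar The Whitehead group of the symmetric group $S_m$ is trivial (\cite{oliver}, Theorem~14.1). Nevertheless, for each prime $p\leq m$, the number of generators of $\hK_n(\Z S_m)$ has growth $n^{\lfloor m/p\rfloor}$. The map $\iota_n$ is surjective for all large $n$ if and only if $m<p^2$.

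\end{document}
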